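\documentclass[a4paper,11pt]{amsart}
\usepackage{lmodern,amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\setlist[itemize]{leftmargin=*}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\e}{{\rm e}}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\ee}{\varepsilon}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\1}{\mathbf 1}
\newcommand{\HH}{\mathbb H}
\newcommand{\BB}{\mathbb B}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Exp}{\mathbb E}
\newcommand{\X}{\mathcal X}
\newcommand{\W}{\mathcal W}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
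\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator*{\Res}{Res}

\title{Joint distribution of consecutive terms of the Stern sequence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that two consecutive terms of the Stern diatomic sequence behave as independent integers, up to their coprimality and the size of their ratio, in thin ensembles of dimension close to~$1$. These include the fractions whose partial quotients are bounded by a large constant. The result holds for arbitrary bounded test functions, with a power saving. The proof combines degree lowering for Gowers norms with uniform bounds for a transfer operator.
\end{abstract}

\maketitle

\section{Introduction}

The Stern diatomic sequence is given by
$$ s(0)=0,\qquad s(1)=1,\qquad s(2n)=s(n),\qquad s(2n+1)=s(n)+s(n+1). $$
Bettin, Drappeau and Spiegelhofer~\cite{BDS} proved that~$\log s(n)$ is asymptotically Gaussian when~$n$ is uniform in~$\mathcal I_N=\Z\cap[2^N,2^{N+1})$. Their theorem describes the size of the terms. Here we ask which integers occur, and we ask it for the pair~$(s(n),s(n+1))$, on which the recurrence acts.

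This is a question about continued fractions. Let~$n\geq2$ be even. Delete the leading digit of its binary expansion, and let~$a_1,\dotsc,a_K$ be the lengths of the remaining runs of equal digits, read from the right. By induction,
$$ \frac{s(n)}{s(n+1)}=[0;a_1,\dotsc,a_K,1], $$
and every rational in~$(0,1)$ is obtained once, in lowest terms~\cite{CW}. Put
$$ \X=\{(c,d)\in\Z^2:\ 1\leq c\leq d,\ \gcd(c,d)=1\},\qquad \X_T=\{(c,d)\in\X:\ d\leq T\}. $$
Given a weight~$w$ on~$\N=\{1,2,\dotsc\}$, we define
$$ F_w(c,d)=w(a_1)\dotsm w(a_K)\qquad\text{if }(c,d)\in\X,\quad c/d=[0;a_1,\dotsc,a_K,1], $$
and~$F_w=0$ outside~$\X$. For~$w:\N\to[0,1]$ with~$w(1)>0$, and an integer~$T\geq2$, let~$\Prob_{w,T}$ be the probability measure on the even~$n\geq2$ with~$s(n+1)\leq T$ which is proportional to~$F_w(s(n),s(n+1))$. There are three basic examples.
\begin{itemize}
\item For~$w=\1$, the pair~$(s(n),s(n+1))$ is uniform among coprime pairs~$c<d\leq T$.
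\item For~$w(a)=z^a$, each index in~$\mathcal I_N$ has weight~$z^N$, as in the generating series of~\cite{BDS}.
\item For~$w=\1_{[1,M]}$, we obtain the fractions with bounded partial quotients which occur in Zaremba's problem. Their number is~$\asymp T^{2\delta}$, where~$\delta<1$ is the dimension of the associated Cantor set~\cite{Hensley}.
\end{itemize}
We measure the distance from~$w$ to~$\1$ by
$$ \Delta(w)=\sum_{a\geq1}\frac{1-w(a)}{a^2}. $$
It tends to~$0$ as~$z\to1$ in the second example, and as~$M\to\infty$ in the third. A function is \emph{$1$-bounded} if its modulus is at most~$1$. We write~$[T]=\Z\cap[1,T]$, and for~$f:[T]\to\C$ we let
$$ D(f)=\frac1T\max_P\Big|\sum_{n\in P}f(n)\Big|, $$
where~$P$ runs over the arithmetic progressions contained in~$[T]$.

Our main result is that these thin ensembles are close to the uniform one on \emph{every} product set.

\begin{theorem}\label{th:distrib}
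There are absolute constants~$\eta,\Delta_0>0$ with the following property. Let~$w:\N\to[0,1]$ satisfy~$\Delta(w)\leq\Delta_0$. For all~$T\geq2$ and all sets~$A,B\subset[T]$,
\begin{equation}\label{eq:sets}
\Prob_{w,T}\big[s(n)\in A,\ s(n+1)\in B\big]=\Prob_{\1,T}\big[s(n)\in A,\ s(n+1)\in B\big]+O\big(\Delta(w)^\eta+T^{-\eta}\big).
\end{equation}
Moreover, for all $1$-bounded~$f,g:[T]\to\C$,
\begin{equation}\label{eq:inverse}
\Exp_{w,T}\big[f(s(n))\,g(s(n+1))\big]\ll\min\big(D(f),D(g)\big)^\eta.
\end{equation}
The implied constants are absolute.
\end{theorem}

\begin{remark}
\begin{itemize}
\item For~$w=\1_{[1,M]}$, the two measures in~\eqref{eq:sets} are asymptotically singular. The product structure of~$A\times B$ is therefore essential.
\item If~$f$ is the M\"obius function, then by the Siegel--Walfisz theorem~\eqref{eq:inverse} saves any power of~$\log T$, whatever~$g$ may be.
\item We have not computed~$\eta$ and~$\Delta_0$. The method needs the dimension to be close to~$1$, and it does not reach the uniform measure on a full row~$\mathcal I_N$ considered in~\cite{BDS}.
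\end{itemize}
\end{remark}

Theorem~\ref{th:distrib} follows from an asymptotic formula with a power saving, valid for each weight separately.

\begin{theorem}\label{th:asymp}
There are absolute constants~$\eta,\Delta_0>0$ with the following property. To each~$w:\N\to[0,1]$ with~$\Delta(w)\leq\Delta_0$ are attached a number~$\delta\leq1$ and a measure~$\nu$ on~$(0,1]$, with~$\delta$ and~$\nu((0,1])$ both equal to~$1+O(\Delta(w)^{1/2})$, such that, if
\begin{equation}\label{eq:def-m}
m(c,d)=\int_{d-1}^d t^{2\delta-1}\,\nu\Big(\Big(\frac{c-1}t,\frac ct\Big]\Big)\dd t,
\end{equation}
then for all~$T\geq1$ and all $1$-bounded~$f,g:[T]\to\C$,
\begin{equation}\label{eq:asymp}
\sum_{(c,d)\in\X_T}F_w(c,d)f(c)g(d)=\sum_{(c,d)\in\X_T}m(c,d)f(c)g(d)+O(T^{2\delta-\eta}).
\end{equation}
The implied constants are absolute.
\end{theorem}

The only arithmetic condition left on the right of~\eqref{eq:asymp} is coprimality. The power saving allows~$f$ and~$g$ to be supported on sparse sets, and it allows several thin conditions to be imposed at once. We give one application of each kind.

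\begin{theorem}\label{th:appl}
\begin{enumerate}[label=(\roman*)]
\item In the setting of Theorem~\ref{th:asymp}, for some absolute~$\kappa>0$,
$$ \sum_{d\leq T}\Big|\sum_{p\ \mathrm{prime}}F_w(p,d)\log p-\nu((0,1])\,d^{2\delta-1}\Big|\ll T^{2\delta}\e^{-\kappa\sqrt{\log T}}. $$
In particular, for some absolute~$M$, all but~$O(T\e^{-\kappa\sqrt{\log T}})$ integers~$d\leq T$ are the denominator of a reduced fraction~$p/d<1$ with~$p$ prime and all partial quotients at most~$M$.
\item For all~$k\geq2$ and~$\alpha\in(0,1)$, there is~$M$ such that the following holds for large~$T$. Every set~$A\subset[T]$ with~$|A|\geq\alpha T$ contains at least~$T^{k-\alpha}$ tuples~$n_1<\dotsb<n_k$ such that, for all~$i<j$, we have~$\gcd(n_i,n_j)\leq M$ and all partial quotients of~$n_i/n_j$ are at most~$M$.
\end{enumerate}
\end{theorem}

\section{Overview}

Earlier results at the scale of individual integers involve one free function. Bourgain and Kontorovich~\cite{BK} proved by the circle method that almost every integer is the denominator of a fraction with partial quotients at most~$50$. Huang~\cite{Huang} lowered this bound to~$5$, and Magee, Oh and Winter~\cite{MOW} obtained a power saving in the exceptional set. For large~$M$, these statements follow from the case~$f=\1$ of Theorem~\ref{th:asymp}. The recent preprints of Shkredov~\cite{Shkredov} and Zhang~\cite{Zhang} concern the existence of a numerator for every denominator, and are not used here.

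The direct Fourier argument does not extend to two free functions. Expanding both~$f$ and~$g$ in additive characters costs a factor~$T$. Even square-root cancellation in the exponential sums would then give an error~$T^{1+\delta}$, which exceeds the main term. The affine sieve~\cite{BGS} does treat both coordinates, but only through congruence conditions.

The closest precedent that we know for two arbitrary sequences is the bound of Duke, Friedlander and Iwaniec~\cite{DFI} for bilinear forms in Kloosterman fractions. It was refined by Bettin and Chandee~\cite{BC}, and applied to Dedekind sums by Banks and Shparlinski~\cite{BS}. Its proof uses amplification and the Weil bound, and so depends on the algebraic form of the kernel.

\subsection{An inverse theorem}

Our main tool is a bound of this type for every kernel which is multiplicative in the partial quotients.

\begin{theorem}\label{th:inverse}
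There is an absolute~$\eta_0>0$ such that, for all $1$-bounded~$w:\N\to\C$ and~$f,g:[T]\to\C$,
$$ \cB(f,g):=\sum_{(c,d)\in\X_T}F_w(c,d)f(c)g(d)\ll T^2\min\big(D(f),D(g)\big)^{\eta_0}. $$
The implied constant is absolute.
\end{theorem}

\subsection{A heuristic toward Theorem~\ref{th:inverse}}

Write~$x\in\X$ as~$\gamma v$, where the matrix~$\gamma$ encodes the first few partial quotients. The weight factors as a function of~$\gamma$ times a function of~$v$. The Cauchy--Schwarz inequality removes both factors and leaves four linear forms in~$v$. So~$\cB(f,g)$ is controlled by the Gowers $U^3$-norm of~$f$.

To exclude quadratic structure, suppose that~$F_w(c+k,d)\overline{F_w(c,d)}$ correlates with a linear phase in~$c$. In the variable~$v$, the shift by~$k$ is governed by the second row of~$\gamma$, and the frequency by the first row. An argument of Gowers~\cite{Gowers} shows that such a frequency must be roughly additive in the shift. But one row of a unimodular matrix is very far from being an additive function of the other. This forces the frequency to be near a rational with small denominator.

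\subsection{Outline of the proof}

In Section~\ref{sec:inverse} we turn this heuristic into a proof. We use the degree-lowering method of Peluse~\cite{Peluse} and Peluse--Prendiville~\cite{PP}, including their passage to dual functions and the dual--difference interchange; see also~\cite{Prendiville}.

Theorem~\ref{th:inverse} reduces Theorem~\ref{th:asymp} to counting in progressions, at the cost of a factor~$T^{O(1-\delta)}$. We therefore need this count with a power saving which is \emph{uniform in~$w$}. For a fixed finite alphabet a power saving is proved in~\cite{MOW}. In Section~\ref{sec:operator} we obtain the uniform version for the transfer operator. Large imaginary parts are treated by oscillation, in the spirit of Dolgopyat's method~\cite{BV}, and large moduli by the multiplicity argument of Sarnak--Xue~\cite{SX} and Gamburd~\cite{Gamburd}.

Section~\ref{sec:measure} studies the measure~$\nu$ and the main term. Theorems~\ref{th:distrib} and~\ref{th:asymp} are proved in Section~\ref{sec:proof}, and Theorem~\ref{th:appl} in Section~\ref{sec:appl}.

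Throughout, $C$ and~$\kappa$ denote a large and a small positive absolute constant, which may change from line to line. We write~$F=F_w$, $F_T=F\1_{\X_T}$, $e(t)=\e^{2\pi it}$ and~$e_\alpha(n)=e(\alpha n)$. For real~$t$, $\|t\|$ is the distance from~$t$ to~$\Z$. Functions on~$[T]$ are extended by zero.

\section{Bilinear sums and degree lowering}\label{sec:inverse}

\subsection{Words}

Let~$M_a=\left(\begin{smallmatrix}0&1\\1&a\end{smallmatrix}\right)$. A \emph{word} is a product
$$ \gamma=M_{a_1}\dotsm M_{a_K}=\begin{pmatrix}p^-&p\\q^-&q\end{pmatrix}\qquad(a_i\geq1). $$
The matrix determines the~$a_i$, and its entries lie in~$[0,q]$. Each of the fractions~$p/q$ and~$q^-/q$ determines~$\gamma$ up to two choices. We put~$F(\gamma)=\prod w(a_i)$ and regard vectors as columns. Each~$x\in\X$ equals~$\gamma_x\binom11$ for a unique word~$\gamma_x$, possibly empty, and
\begin{equation}\label{eq:mult}
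F(\gamma v)=F(\gamma)F(v)\qquad(v\in\Z^2,\ 1\leq v_1\leq v_2).
\end{equation}
Among the words with~$q\leq Q$, a given row with largest entry~$R$ occurs~$O(Q/R)$ times. So there are~$O(Q^2)$ such words, of which~$O(QR)$ have a row with entries at most~$R$.

For~$2\leq G\leq Q$, let~$\W_G$ be the set of words with~$q^-<G\leq q$, and~$\W_{G,Q}$ the subset on which~$q\leq Q$. A word has a prefix in~$\W_G$ exactly when~$q\geq G$, and this prefix is unique.

\begin{lemma}\label{lem:cut}
All but~$O(T^2G/Q+TG^2)$ elements of~$\X_T$ can be written uniquely as~$\gamma v$, with~$\gamma\in\W_{G,Q}$ and~$v\in\X\cap[T/G]^2$.
\end{lemma}

\begin{proof}
If~$x_2\geq2G$, then~$x=\gamma v$ with~$\gamma\in\W_G$, $v\in\X$, and~$|x_1q^--x_2p^-|=v_2\leq T/q$. Suppose~$q>Q$. For given~$x_2$ and~$p^-\leq q^-<G$, there are~$O(1+T/(Qq^-))$ possible values of~$x_1$. Summing gives the bound.
\end{proof}

The next lemma expresses the failure of additivity mentioned in the overview.

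\begin{lemma}\label{lem:energy}
Let~$S$ be a set of integer $2\times2$ matrices with entries in~$[0,Q]$ and the same determinant~$\epsilon=\pm1$. Assume that their first rows are distinct, or that their second rows are distinct. Then~$\gamma_1-\gamma_2=\gamma_3-\gamma_4$ has~$O(Q^{11/2})$ solutions in~$S$.
\end{lemma}

\begin{proof}
Exchanging rows if needed, assume that the second rows are distinct. Write~$\gamma_1-\gamma_2=\left(\begin{smallmatrix}a'&b'\\c'&d'\end{smallmatrix}\right)$, and let~$h$ be its determinant. The case~$c'=0$ gives~$O(Q^5)$ solutions.

Fix~$\gamma_1,\gamma_2$ with~$c'\neq0$, and write~$\gamma_4=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$. The determinant conditions on~$\gamma_4$ and~$\gamma_3$ are
$$ ad-bc=\epsilon,\qquad ad'+a'd-bc'-b'c=-h. $$
Eliminating~$b$ gives
$$ (cd'-dc')(a'c-ac')=hc^2+hc'c+\epsilon c'^2. $$
The right side is a nonzero polynomial in~$c$. Its roots account for~$O(Q)$ rows~$(c,d)$. For each other~$c$, the divisor bound leaves~$O(Q^{1/2})$ values of~$cd'-dc'$, and so of~$d$. There are thus~$O(Q^{3/2})$ choices of~$\gamma_4$ for each of the~$O(Q^4)$ pairs~$(\gamma_1,\gamma_2)$.
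\end{proof}

\subsection{Removing the weights}

In the rest of this section, $|w|\leq1$, the number~$\lambda>0$ is smaller than a suitable absolute constant, and~$T\geq\lambda^{-C_0}$ for a large absolute~$C_0$. We write~$X\succeq Y$ or~$Y\preceq X$ for~$X\geq\lambda^CY$. We call~$\theta\in\R$ \emph{major} if~$\|r\theta\|\preceq1/T$ for some positive integer~$r\preceq1$.

\begin{lemma}\label{lem:cs}
Let~$f,g$ be $1$-bounded, and assume~$|\cB(f,g)|\geq\lambda T^2$.
\begin{enumerate}[label=(\roman*)]
\item For~$\succeq T$ integers~$h\in(-T,T)$ there is~$\phi(h)\in\R$ with
$$ \Big|\sum_nf(n+h)\overline{f(n)}e(\phi(h)n)\Big|\succeq T. $$
\item If~$f=e_\alpha$ and~$g=e_\beta$ on~$[T]$, then~$\alpha$ and~$\beta$ are major.
\item If~$g$ is the indicator function of a progression, then~$D(f)\succeq1$.
\end{enumerate}
The same holds with the roles of~$f$ and~$g$ exchanged.
\end{lemma}

\begin{proof}
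Put~$\Psi(x)=f(x_1)g(x_2)$, $G=\lambda^{-22}$, $Q=\lambda^{-24}$ and~$V=T/G$. By Lemma~\ref{lem:cut} and~\eqref{eq:mult},
$$ \sum_{v\in[V]^2}\Big|\sum_{\gamma\in\W_{G,Q}}F(\gamma)\Psi(\gamma v)\Big|\geq\tfrac12\lambda T^2. $$
Let~$\Sigma(\gamma,\gamma')=\sum_{v\in[V]^2}\Psi(\gamma v)\overline{\Psi(\gamma'v)}$. The Cauchy--Schwarz inequality gives
$$ \sum_{\gamma,\gamma'\in\W_{G,Q}}|\Sigma(\gamma,\gamma')|\geq\tfrac14\lambda^{10}Q^4V^2. $$
So for some~$\gamma'$, at least~$\lambda^{11}Q^2$ words~$\gamma$ satisfy
\begin{equation}\label{eq:four}
|\Sigma(\gamma,\gamma')|\geq\lambda^{11}V^2\succeq T^2.
\end{equation}
Discard the~$O(Q)$ words which share a row with~$\gamma'$. At least~$Q^{3/2}$ words remain. Rows are primitive and nonnegative, so for each remaining~$\gamma$ the four rows of~$\gamma$ and~$\gamma'$ are pairwise independent.

(i) Fix such a~$\gamma$. Convolve~$\1_{[V]^2}$ with the uniform probability measure on a square of side~$\lambda^{12}V$. This changes it by~$O(\lambda^{12}V^2)$ in~$\ell^1$, and the Fourier transform of the result has $L^1$-norm~$O(\lambda^{-12})$. Hence for some~$\xi\in\R^2$,
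$$ \Big|\sum_{v\in\Z^2}\Psi(\gamma v)\overline{\Psi(\gamma'v)}e(\xi\cdot v)\Big|\succeq T^2. $$
Since~$\gamma'$ is unimodular, $e(\xi\cdot v)$ is a product of functions of the two coordinates of~$\gamma'v$. The sum thus has the form~$\sum_v\prod_{i\leq4}f_i(L_iv)$, with $1$-bounded~$f_i$ supported on~$[T]$, $f_1=f$ and~$f_2=g$. It is unchanged if we work modulo a prime~$\varpi\in(4Q^2T,8Q^2T]$, and the forms~$L_i$ remain pairwise independent modulo~$\varpi$.

Three applications of the Cauchy--Schwarz inequality, shifting~$v$ along the kernels of~$L_2,L_3,L_4$, bound the sum by~$\varpi^2\|f\|_{U^3(\Z/\varpi\Z)}$. This is the generalized von Neumann inequality; see~\cite[Section~2]{GW}. With~$f_h(n)=f(n+h)\overline{f(n)}$, we obtain
$$ T^4\preceq\sum_h\int_0^1|\widehat{f_h}|^4\leq T\sum_{|h|<T}\sup|\widehat{f_h}|^2, $$
which gives~(i).

(ii) Now~$\Sigma(\gamma,\gamma')$ is the sum of a linear phase over the lattice points of a convex set. Let~$u$ be the second column of~$\gamma-\gamma'$. Summing over~$v_2$ first, we deduce from~\eqref{eq:four} that~$\|u_1\alpha+u_2\beta\|\preceq1/T$. This holds for at least~$\frac12Q^{3/2}$ vectors~$u\in[-Q,Q]^2$, and so for two independent ones. Cramer's rule gives~(ii).

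(iii) Split the sum in~\eqref{eq:four} according to the value of~$(\gamma'v)_1\in[T]$. On one of these lines the sum is~$\succeq T$. Along this line, $f((\gamma'v)_1)$ is constant, $(\gamma v)_1$ is a nonconstant affine function, and the remaining conditions on~$v$ define a progression.

All three arguments are symmetric in the two coordinates.
\end{proof}

\subsection{Correlations of short shifts}

Let~$\mathbf e_1,\mathbf e_2$ be the standard basis of~$\Z^2$.

\begin{proposition}\label{prop:key}
There is an absolute~$C_1$ with the following property. If~$i\in\{1,2\}$, $k\in\Z$, $|k|\leq\lambda^{C_1}T$ and
$$ \Big|\sum_{x\in\Z^2}F_T(x+k\mathbf e_i)\overline{F_T(x)}e(\theta x_i)\Big|\geq\lambda T^2, $$
then~$\theta$ is major.
\end{proposition}

\begin{proof}
Put~$Q=\lambda^{-450}$, $G=\lambda^2Q$ and~$V=T/G$, and take~$C_1$ so large that~$|k|Q\leq\lambda^6V$. By Lemma~\ref{lem:cut}, we may write~$x=\gamma v$ with~$\gamma\in\W_{G,Q}$, at the cost of an error~$O(\lambda^2T^2)$. Let~$r_\gamma$ be the $i$-th row of~$\gamma$, and let~$y_\gamma=\gamma^{-1}\mathbf e_i$. Then
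$$ x_i=r_\gamma\cdot v,\qquad x+k\mathbf e_i=\gamma(v+ky_\gamma). $$
The vector~$y_\gamma$ is the \emph{other} row of~$\gamma$, rotated by a right angle and multiplied by~$\det\gamma$.

We first separate the variables. Cut~$[V]^2$ into a grid of~$O(\lambda^{-12})$ boxes with sides~$\asymp\lambda^6V$. For each~$\gamma$, discard the~$O(\lambda^{-6})$ boxes which come within~$2\lambda^6V$ of one of the lines~$v_1=0$, $v_1=v_2$, $(\gamma v)_2=T$. The total error is~$O(\lambda^6Q^2V^2)=O(\lambda^2T^2)$. On any other box, the summand either vanishes identically or, by~\eqref{eq:mult}, equals
$$ |F(\gamma)|^2F(v+ky_\gamma)\overline{F(v)}e(\theta r_\gamma\cdot v). $$
It follows that there is a box~$\Omega$ such that
\begin{equation}\label{eq:box}
\Big|\sum_{v\in\Omega}\overline{F(v)}\,b(v+ky_\gamma)e(\theta r_\gamma\cdot v)\Big|\geq\lambda^{18}V^2,\qquad b=F\1_{[2V]^2},
\end{equation}
for at least~$\lambda^{18}Q^2$ words~$\gamma$. Discard those which have a row with entries at most~$\lambda^{19}Q$. Each row then occurs~$O(\lambda^{-19})$ times. We can therefore select a set~$S$ of at least~$\lambda^{38}Q^2$ words satisfying~\eqref{eq:box}, with a common determinant and distinct vectors~$y_\gamma$.

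Let~$\omega=\lambda^{56}$. Below, the letter~$u$ denotes coefficients of modulus~$1$. Summing~\eqref{eq:box} over~$S$ and applying the Cauchy--Schwarz inequality in~$v$, we get
$$ \omega^2Q^4V^2\leq\sum_{v\in\Z^2}\Big|\sum_{\gamma\in S}u_\gamma b(v+ky_\gamma)e(\theta r_\gamma\cdot v)\Big|^2. $$
Expand the square, writing~$y_j,r_j$ for~$y_{\gamma_j},r_{\gamma_j}$, and replace~$v$ by~$v-ky_2$. The factors~$b$ now depend only on~$v$ and~$t=y_1-y_2$. So the right side is at most
$$ \sum_{t\in\Z^2\cap[-Q,Q]^2}\ \sum_{v\in[2V]^2}\Big|\sum_{y_1-y_2=t}u_{\gamma_1,\gamma_2}e\big(\theta(r_1-r_2)\cdot v\big)\Big|. $$
A second application of the Cauchy--Schwarz inequality gives
$$ \omega^4Q^6V^2\ll\sum_{y_1-y_2=y_3-y_4}\Big|\sum_{v\in[2V]^2}e\big(\theta(r_1-r_2-r_3+r_4)\cdot v\big)\Big|. $$
The outer sum has~$O(Q^6)$ terms. Hence the inner sum is~$\gg\omega^4V^2$ for~$\gg\omega^4Q^6=\lambda^{-1}Q^{11/2}$ quadruples.

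If~$r_1-r_2=r_3-r_4$ for such a quadruple, then~$\gamma_1-\gamma_2=\gamma_3-\gamma_4$. By Lemma~\ref{lem:energy}, this fails for at least one of them. A nonzero coordinate~$r$ of~$r_1-r_2-r_3+r_4$ then satisfies~$|r|\leq2Q$ and~$\|r\theta\|\ll\omega^{-4}/V$.
\end{proof}

\subsection{Lowering the degree}

\begin{proposition}\label{prop:lower}
If~$f,g$ are $1$-bounded and~$|\cB(f,g)|\geq\lambda T^2$, then there are~$\alpha,\beta\in\R$ such that~$|\cB(e_\alpha,g)|\succeq T^2$ and~$|\cB(f,e_\beta)|\succeq T^2$.
\end{proposition}

\begin{proof}
We construct~$\alpha$. The proof for~$\beta$ is the same, with~$i=2$ in Proposition~\ref{prop:key}. The dual function
$$ \psi(c)=\frac1T\sum_dF_T(c,d)g(d) $$
is $1$-bounded and supported on~$[T]$. By the Cauchy--Schwarz inequality, $\cB(\overline\psi,g)=T\sum|\psi|^2\geq\lambda^2T^2$. By Lemma~\ref{lem:cs}(i), there are~$\succeq T$ integers~$h\in(-T,T)$ with
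\begin{equation}\label{eq:U3}
\Big|\sum_c\psi(c+h)\overline{\psi(c)}e(\phi(h)c)\Big|\succeq T.
\end{equation}

Let~$H\in[T]$. Some interval of length~$H$ contains a set~$\mathcal H$ of~$\succeq H$ of these integers. Sum~\eqref{eq:U3} over~$\mathcal H$ and insert the definition of~$\psi(c+h)$. For suitable~$u_h$ of modulus~$1$, this gives
$$ \sum_{c,d\in[T]}\Big|\sum_{h\in\mathcal H}u_hF_T(c+h,d)e(\phi(h)c)\Big|\succeq HT^2. $$
Apply the Cauchy--Schwarz inequality, extend the sum to all~$c\in\Z$, and expand. We find~$h'\in\mathcal H$ such that, for~$\succeq H$ elements~$h\in\mathcal H$,
$$ \Big|\sum_xF_T(x+(h-h')\mathbf e_1)\overline{F_T(x)}e\big((\phi(h)-\phi(h'))x_1\big)\Big|\geq\lambda_1T^2. $$
Here~$\lambda_1=\lambda^C$ does not depend on~$H$. We now choose~$H=\lfloor\lambda_1^{C_1}T\rfloor$. By Proposition~\ref{prop:key}, $\phi(h)-\phi(h')$ is major for~$\succeq T$ values of~$h$.

For any fixed~$C'$, the major numbers are covered modulo~$1$ by~$\preceq1$ intervals of length~$\lambda^{C'}/T$. So there is a single~$\theta$ such that~\eqref{eq:U3} holds with~$\theta$ in place of~$\phi(h)$, for~$\succeq T$ values of~$h$. By Parseval's identity,
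$$ T^3\preceq\sum_h\Big|\sum_c\psi(c+h)\overline{\psi(c)}e(\theta c)\Big|^2\leq T\sup_\alpha\Big|\sum_c\psi(c)e(\alpha c)\Big|^2. $$
The last sum over~$c$ equals~$\cB(e_\alpha,g)/T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:inverse}]
Assume~$|\cB(f,g)|\geq\lambda T^2$. By symmetry it is enough to show~$D(f)\succeq1$. If~$T<\lambda^{-C_0}$, this follows from~$D(f)\geq\|f\|_\infty/T\geq\lambda/T$.

Otherwise, Proposition~\ref{prop:lower} gives~$\beta$ with~$|\cB(f,e_\beta)|\succeq T^2$, and then~$\alpha$ with~$|\cB(e_\alpha,e_\beta)|\succeq T^2$. By Lemma~\ref{lem:cs}(ii), $\beta$ is major. For any fixed~$C'$, we can thus split~$[T]$ into~$\preceq1$ progressions on each of which~$e_\beta$ varies by at most~$\lambda^{C'}$. For one of them, $P$ say, we have~$|\cB(f,\1_P)|\succeq T^2$. Lemma~\ref{lem:cs}(iii) completes the proof.
\end{proof}

\section{Properties of the transfer operator}\label{sec:operator}

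\subsection{Definitions}

From now on~$w$ takes values in~$[0,1]$, and~$\Delta=\Delta(w)$. Let~$\Gamma(\ell)\subset SL_2(\Z)$ be the principal congruence subgroup. Let~$\rho$ be an irreducible unitary representation of~$GL_2(\Z)$ which is trivial on some~$\Gamma(\ell)$. The least such~$\ell$ is its \emph{level}. We use two facts about these groups.

The first is
\begin{equation}\label{eq:dim}
\dim\rho\gg\ell^{1/2}.
\end{equation}
Indeed, an irreducible constituent of~$\rho|_{SL_2(\Z)}$ also has level~$\ell$, and is a tensor product over the prime powers~$p^k\|\ell$. The matrix~$U=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ has order~$p^k$ in the factor at~$p$, because~$U^{p^{k-1}}$ normally generates the kernel of reduction modulo~$p^{k-1}$ in~$SL_2(\Z/p^k\Z)$. So a primitive $\ell$-th root of unity is an eigenvalue of~$\rho(U)$. Modulo~$\ell$, the matrix~$U$ is conjugate to~$U^{a^2}$ for every unit~$a$, and there are~$\gg\ell^{1/2}$ squares of units.

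The second is the uniform lattice point count~\cite[Theorem~3.2]{NS}: for some~$\kappa>0$, each coset of~$\Gamma(\ell)$ in~$SL_2(\Z)$ contains~$\ll Q^2/[SL_2(\Z):\Gamma(\ell)]+Q^{2-\kappa}$ matrices of norm at most~$Q$. Exchanging columns gives the same bound in determinant~$-1$. By Schur's orthogonality relations, there is therefore an absolute~$A\geq2$ such that
\begin{equation}\label{eq:schur}
\sum_{\gamma\in\W_{G,Q}}|\langle u,\rho(\gamma)u'\rangle|^2\ll Q^2\ell^{-1/2}\|u\|^2\|u'\|^2\qquad(Q\geq\ell^A).
\end{equation}

Words act on~$[0,1]$ by M\"obius maps, with~$|\gamma'(y)|=(q+q^-y)^{-2}$; in this section a prime denotes a derivative of such a map. For~$\tau=\sigma+it$ with~$\sigma>\frac12$, and~$\varphi$ a $C^1$ function on~$[0,1]$ with values in the space of~$\rho$, let
$$ \HH_{\tau,w}[\varphi](y)=\sum_{a\geq1}\frac{w(a)}{(a+y)^{2\tau}}\rho(M_a)^{-1}\varphi\Big(\frac1{a+y}\Big). $$
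For~$\sigma>1$ we have the absolutely convergent series
$$ S_\tau[\varphi]=\sum_{x\in\X}\frac{F(x)}{x_2^{2\tau}}\rho(\gamma_x)^{-1}\varphi\Big(\frac{x_1}{x_2}\Big)=\sum_{K\geq0}\HH_{\tau,w}^K[\varphi](1). $$

\begin{proposition}\label{prop:merom}
There are absolute~$\eta_1,\Delta_0>0$ such that, for~$\Delta\leq\Delta_0$, the function~$S_\tau[\varphi]$ continues meromorphically to~$\sigma\geq1-\eta_1$. It has no pole there if~$\rho$ is nontrivial. If~$\rho$ is trivial, its only possible pole is simple and lies at a real point~$\delta=1+O(\Delta^{1/2})$ depending only on~$w$, and
\begin{equation}\label{eq:def-nu}
\nu(\varphi):=2\zeta(2)\Res_{\tau=\delta}S_\tau[\varphi]=\int_0^1\varphi(y)\dd y+O\big(\Delta^{1/2}\|\varphi\|_{C^1}\big).
\end{equation}
For~$|\sigma-1|\leq\eta_1$ and~$|\tau-1|\geq\eta_1$, we have~$S_\tau[\varphi]\ll(\ell+|t|)^C\|\varphi\|_{C^1}$.
\end{proposition}

The proof depends on the size of~$R=\max(\ell,|t|)$.

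\subsection{Large parameters}

Put~$G=R^A$, $Q=GR^{1/100}$ and~$E=R^{1/500}$. Take~$\eta_1\leq1/(1000(A+1))$, so that~$Q^{2\eta_1}\leq E$. For~$|\sigma-1|\leq\eta_1$, define
$$ \BB[\varphi](y)=\sum_{\gamma\in\W_G}F(\gamma)|\gamma'(y)|^\tau\rho(\gamma)^{-1}\varphi(\gamma y),\qquad \|\varphi\|_R=\|\varphi\|_\infty+R^{-2}\|\varphi'\|_\infty. $$

\begin{lemma}\label{lem:large}
There is an absolute~$R_0$ such that~$\|\BB\|_R\ll E$ and~$\|\BB^2\|_R\leq\frac12$ for~$R\geq R_0$.
\end{lemma}

\begin{proof}
For given~$q^-$, there are~$O(q^-)$ choices for a word without its last letter, and~$q$ then runs through a progression of difference~$q^-$. So for~$Y\geq G$, the sum of~$q^{-2\sigma}$ over the words of~$\W_G$ with~$q\geq Y$ is~$O(GY^{1-2\sigma})$. In particular,
\begin{equation}\label{eq:tails}
\sum_{\W_G}q^{-2\sigma}\ll E,\qquad\sum_{\W_G\smallsetminus\W_{G,Q}}q^{-2\sigma}\ll ER^{-1/100}.
\end{equation}
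Hence~$\|\BB\varphi\|_\infty\ll E\|\varphi\|_\infty$ and~$\|(\BB\varphi)'\|_\infty\ll E(R\|\varphi\|_\infty+G^{-2}\|\varphi'\|_\infty)$. This gives the first claim. Let~$\|\varphi\|_R=1$. We also get~$R^{-2}\|(\BB^2\varphi)'\|_\infty\ll E^2/R$, so it remains to bound~$\|\BB^2\varphi\|_\infty$.

Write~$\BB^2[\varphi](y)$ as a sum over the products~$\gamma_1\gamma_2$. By~\eqref{eq:tails}, we may restrict both words to~$\W_{G,Q}$, with error~$O(E^2R^{-1/100})$. Next we replace~$\varphi(\gamma_1\gamma_2y)$ by~$\varphi(\gamma_10)$, and~$|\gamma_1'(\gamma_2y)|^\tau$ by~$|\gamma_1'(\gamma_20)|^\tau$, with error~$O(E^2R^2G^{-2})$. What remains is
$$ \Sigma=\sum_{\gamma_1,\gamma_2\in\W_{G,Q}}\alpha_{\gamma_2}\,\rho(\gamma_2)^{-1}u_{\gamma_1}\Big(1+\frac{q_1^-}{q_1}\,\frac{p_2}{q_2}\Big)^{-2\tau}, $$
where the scalars~$\alpha_{\gamma_2}$ and the vectors~$u_{\gamma_1}$ have norm at most~$EG^{-2}$. We pair~$\Sigma$ with a unit vector~$u'$.

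Suppose~$R=\ell$. For each~$\gamma_1$, apply the Cauchy--Schwarz inequality and~\eqref{eq:schur} to the sum over~$\gamma_2$. This gives~$\langle\Sigma,u'\rangle\ll E^2(Q/G)^4R^{-1/4}$.

Suppose~$R=|t|$. Let~$\mathbb K$ be the operator on~$L^2([0,2])$ with kernel~$(1+yz)^{-2\tau}$. The kernel of~$\mathbb K\mathbb K^*$ at~$(y_1,y_2)$ is an integral over~$z$ whose phase has derivative
$$ -\frac{2t(y_1-y_2)}{(1+y_1z)(1+y_2z)}. $$
Integrating by parts, it is~$\ll\min(1,(R|y_1-y_2|)^{-1})$. Schur's test gives~$\|\mathbb K\|\ll R^{-1/3}$.

The fractions~$q_1^-/q_1$ are $Q^{-2}$-separated and occur at most twice each, and the same is true of the~$p_2/q_2$. Replace each fraction by an interval of length~$Q^{-2}$. The kernel changes by~$O(RQ^{-2})$, so the matrix of its values has norm~$\ll Q^2(\|\mathbb K\|+RQ^{-2})\ll Q^2R^{-1/3}$. This bound also applies to vectors with entries in a Hilbert space. Applying it to~$(u_{\gamma_1})$ and~$(\overline{\alpha_{\gamma_2}}\rho(\gamma_2)u')$ gives~$\langle\Sigma,u'\rangle\ll E^2(Q/G)^4R^{-1/3}$.

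All these bounds are negative powers of~$R$.
\end{proof}

For~$\sigma>1$, splitting off the prefix in~$\W_G$ gives~$S_\tau=S_\tau^0+S_\tau\circ\BB$, where~$S^0_\tau$ is the sum over the~$O(G^2)$ words with~$q<G$. By Lemma~\ref{lem:large}, $S_\tau=S_\tau^0\circ(\Id-\BB)^{-1}$. This proves Proposition~\ref{prop:merom} in the range~$R\geq R_0$.

\subsection{Bounded parameters}

There remain finitely many~$\rho$, and~$|t|\leq R_0$. First take~$w=\1$ and~$\sigma=1$. For words of length~$K$ we have~$|\gamma'|\ll2^{-K}$ and~$\sum_\gamma|\gamma'|\ll1$. Thus~$\|\HH^K\varphi\|_\infty\ll\|\varphi\|_\infty$ and
$$ \|\HH^K\varphi\|_{C^1}\ll2^{-K}\|\varphi\|_{C^1}+\|\varphi\|_\infty. $$
By Hennion's theorem~\cite{Hennion}, these inequalities and the compactness of~$C^1\subset C^0$ bound the essential spectral radius by~$\frac12$. So~$\Id-\HH$ is invertible unless~$\HH\varphi=\varphi$ for some~$\varphi\neq0$.

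In that case, $\psi(y)=(1+y)\varphi(y)$ satisfies
$$ \psi(y)=\sum_{a\geq1}\frac{1+y}{(a+y)(a+y+1)}\,(a+y)^{-2it}\rho(M_a)^{-1}\psi\Big(\frac1{a+y}\Big), $$
and the positive coefficients sum to~$1$. At any point~$y_0$ where~$\|\psi\|$ is maximal, strict convexity gives
$$ \psi(y_0)=(a+y_0)^{-2it}\rho(M_a)^{-1}\psi\Big(\frac1{a+y_0}\Big)\qquad(a\geq1). $$
Let~$a\to\infty$ in a class modulo~$\ell$, on which~$\rho(M_a)$ is constant. We find that~$\|\psi\|$ is also maximal at~$0$, and that~$(a+y_0)^{-2it}$ converges, so~$t=0$. Taking~$y_0=0$, we see that~$\psi(0)$ is fixed by every~$\rho(M_a)$. The~$M_a$ generate~$GL_2(\Z)$, so~$\rho$ is trivial.

In this last case~$\HH_{1,\1}$ is the classical Gauss operator; see~\cite{BV}. It has the simple isolated eigenvalue~$1$, with projector~$\varphi\mapsto(\int_0^1\varphi)/((1+y)\log2)$. The corresponding eigenvalue of~$\HH_{\tau,\1}$ has derivative~$-\zeta(2)/\log2$ at~$\tau=1$. Thus~$S_\tau[\varphi]$ has residue~$(\int_0^1\varphi)/(2\zeta(2))$ there.

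By compactness, after reducing~$\eta_1$, the operator~$\Id-\HH_{\tau,\1}$ is invertible for~$|\sigma-1|\leq\eta_1$ and~$R\leq R_0$, except when~$\rho$ is trivial and~$\tau=1$. In this region, the Cauchy--Schwarz inequality gives
$$ \|\HH_{\tau,w}-\HH_{\tau,\1}\|_{C^1}\ll\sum_a(1-w(a))a^{-2\sigma}\ll\Delta^{1/2}. $$
So for small~$\Delta$ the inverse exists and is uniformly bounded for~$w$ too, outside a fixed small disc around the exceptional point. In that disc, the simple eigenvalue and its projector are holomorphic and move by~$O(\Delta^{1/2})$~\cite[Chapter~VII]{Kato}. By Rouch\'e's theorem the eigenvalue equals~$1$ at exactly one point~$\delta=1+O(\Delta^{1/2})$, counted with multiplicity. This point is real by symmetry, and~\eqref{eq:def-nu} follows. This completes the proof of Proposition~\ref{prop:merom}.\qed

\section{The limiting measure}\label{sec:measure}

We will reduce~$\Delta_0$ several times. The exponents~$\kappa$ and~$\eta_j$ do not change when we do so.

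\subsection{Counting in progressions}

Since~$\nu(\1)\neq0$ and~$S_\tau$ converges for~$\sigma>1$, we have~$\delta\leq1$. Let~$\cP_\ell$ be the set of~$r\in(\Z/\ell\Z)^2$ with~$\gcd(r_1,r_2,\ell)=1$.

\begin{proposition}\label{prop:count}
For some absolute~$\eta_2\in(0,\frac12)$, and all~$T\geq1$, $r\in\cP_\ell$ and~$\varphi\in C^1([0,1])$,
$$ \sum_{\substack{x\in\X_T\\x\equiv r\bmod\ell}}F(x)\varphi\Big(\frac{x_1}{x_2}\Big)=\frac{\nu(\varphi)}{\zeta(2)|\cP_\ell|}\,\frac{T^{2\delta}}{2\delta}+O\big(\ell^C\|\varphi\|_{C^1}T^{2-\eta_2}\big). $$
\end{proposition}

\begin{proof}
Decompose the permutation representation on~$\cP_\ell$ into irreducibles. The action is transitive, so the invariant component of~$\1_{\{r\}}$ is the constant~$1/|\cP_\ell|$. Apply Proposition~\ref{prop:merom} to the components of~$\varphi\1_{\{r\}}$ and evaluate at~$(1,1)\in\cP_\ell$. This continues the Dirichlet series of our sum, with residue~$\nu(\varphi)/(2\zeta(2)|\cP_\ell|)$ at~$\delta$.

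Smooth the cutoff~$x_2\leq T$ over a length~$T^{1-\eta_2}$. Since~$F\leq1$, this costs~$O(\|\varphi\|_\infty T^{2-\eta_2})$. Apply Mellin inversion and move the contour to~$\sigma=1-\eta_1$. The remaining integral is~$\ll\ell^C\|\varphi\|_{C^1}T^{2-2\eta_1+C\eta_2}$, which is acceptable for small~$\eta_2$.
\end{proof}

Put
$$ \ee=\frac{4(1-\delta)}{\eta_2}\ll\Delta^{1/2}. $$
We may assume that~$\ee$ is smaller than any given absolute constant. Letting~$T\to\infty$ in Proposition~\ref{prop:count} shows that the functional~$\nu$ is positive. It is therefore a finite measure.

\subsection{Regularity}

Let~$\widehat\nu(z)=\int y^z\dd\nu(y)$.

\begin{lemma}\label{lem:nu}
For every interval~$I$ we have~$\nu(I)\ll|I|^{1-\ee}$. On the line~$\operatorname{Re}z=-\frac12$,
$$ \widehat\nu(z)\ll|z|^{-\kappa},\qquad\widehat\nu(z)-\frac1{z+1}\ll\Delta^\kappa. $$
\end{lemma}

\begin{proof}
For~$0<|I|\leq1$, apply Proposition~\ref{prop:count} with~$\ell=1$, $T=|I|^{-2/\eta_2}$ and a smooth majorant of~$\1_I$. Using only~$F\leq1$, we get~$T^{2\delta}\nu(I)\ll|I|T^2$. This is the first claim. In particular~$\nu(\{0\})=0$, and~$\widehat\nu$ is bounded for~$\operatorname{Re}z\geq-\frac34$.

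Now let~$z=1+it$ with~$|t|\geq2$, and put~$T=\lceil|t|^{2/\eta_2}\rceil$. Take~$f(c)=(c/T)^z$ and~$g(d)=(d/T)^{-it}$. By Proposition~\ref{prop:count} and partial summation,
$$ \cB(f,g)=\frac{\widehat\nu(z)T^{2\delta}}{(2\delta+1)\zeta(2)}+O(T^2/|t|). $$
Comparing sums with integrals gives~$D(g)\ll1/|t|+|t|T^{-1}\log T\ll1/|t|$. Theorem~\ref{th:inverse} then shows that~$\widehat\nu(z)\ll|t|^{\ee-\kappa}$, so~$\widehat\nu$ has power decay on the line~$\operatorname{Re}z=1$. On that line, by~\eqref{eq:def-nu}, we also have
$$ \widehat\nu(z)-\frac1{z+1}\ll\min\big(|z|\Delta^{1/2},|z|^{-\kappa}\big), $$
which is bounded by a power of~$\Delta$. The Phragm\'en--Lindel\"of principle in the strip~$-\frac34\leq\operatorname{Re}z\leq1$ gives both claims.
\end{proof}

\subsection{The main term}

Let~$\Lambda$ be the image of~$t^{2\delta-1}\dd t\dd\nu(y)$ under~$(y,t)\mapsto(ty,t)$. Then~\eqref{eq:def-m} reads
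$$ m(c,d)=\Lambda\big((c-1,c]\times(d-1,d]\big). $$
For~$K\geq1$, define~$m_K$ in the same way from the measure~$\nu_K$ with density~$K\nu([y,y\e^{1/K}])/y$. This density is~$\ll(K/y)^\ee$. Both~$m$ and~$m_K$ vanish for~$c>d$. By Lemma~\ref{lem:nu} and the inequality~$\ee\geq2-2\delta$,
\begin{equation}\label{eq:sup}
m(c,d)\ll T^\ee,\qquad m_K(c,d)\ll T^{2\delta-2}(KT/c)^\ee\qquad(c,d\in[T]).
\end{equation}
Put
$$ J(f,g)=\sum_{c,d\in[T]}m(c,d)f(c)g(d),\qquad\cM(f,g)=\sum_{(c,d)\in\X_T}m(c,d)f(c)g(d), $$
and define~$J_K$ and~$\cM_K$ likewise. Let~$f^{(j)}$ be the restriction of~$f$ to the multiples of~$j$. With~$\mu$ the M\"obius function,
\begin{equation}\label{eq:mobius}
\cM(f,g)=\sum_{j\geq1}\mu(j)J(f^{(j)},g^{(j)}).
\end{equation}
Finally, let~$D^*(f)$ be defined as~$D(f)$, with intervals in place of progressions.

\begin{lemma}\label{lem:model}
For $1$-bounded~$f,g$, we have
\begin{align}
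J(f,g)&\ll T^{2\delta}\min\big(D^*(f),D^*(g)\big)^\kappa,\label{eq:J}\\
J(f^{(j)},g^{(j)})&\ll T^{2\delta}j^{-1-\kappa},\label{eq:Jj}\\
\cM(f,g)&\ll T^{2\delta}\min\big(D(f),D(g)\big)^\kappa,\label{eq:M}\\
\cM(f,g)-\cM_K(f,g)&\ll T^{2\delta}K^{-\kappa},\label{eq:MK}\\
T^{-2\delta}\cM(f,g)-T^{-2}\sum_{(c,d)\in\X_T}f(c)g(d)&\ll\Delta^\kappa+T^{-2}.\label{eq:M1}
\end{align}
\end{lemma}

\begin{proof}
Extend~$f$ and~$g$ to step functions by~$f(x)=f(\lceil x\rceil)$. Put~$g_1(x)=x^{2\delta-1}g(x)$ and~$\widetilde f(t)=\int_0^Tf(x)x^{-1/2-it}\dd x$. The Mellin--Plancherel formula gives
\begin{equation}\label{eq:planch}
J(f,g)=\frac1{2\pi}\int_\R\widehat\nu(-\tfrac12+it)\widetilde f(t)\widetilde{g_1}(-t)\dd t.
\end{equation}
The primitive of~$f$ is bounded by~$\min(x,TD^*(f))$. Integration by parts gives~$\widetilde f(t)\ll(1+|t|)(TD^*(f))^{1/2}$. The analogous bound holds for~$\widetilde{g_1}$, with an extra factor~$T^{2\delta-1}$. Use one of these for~$|t|\leq K$, and Lemma~\ref{lem:nu} for~$|t|>K$. We get
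$$ J(f,g)\ll T^{2\delta}\Big(K^{3/2}\min\big(D^*(f),D^*(g)\big)^{1/2}+K^{-\kappa}\Big). $$
Optimizing~$K$ proves~\eqref{eq:J}.

We have~$\widehat{\nu_K}(z)=\widehat\nu(z)(1-\e^{-z/K})K/z$, so that~$\widehat\nu-\widehat{\nu_K}\ll K^{-\kappa}$ on~$\operatorname{Re}z=-\frac12$. Also~$f^{(j)}$ and~$g^{(j)}$ have $L^2$-norm at most~$(T/j)^{1/2}$. By~\eqref{eq:planch} and~\eqref{eq:sup},
\begin{equation}\label{eq:JK}
(J-J_K)(f^{(j)},g^{(j)})\ll T^{2\delta}K^{-\kappa}j^{-1},\qquad J_K(f^{(j)},g^{(j)})\ll T^{2\delta}K^\ee j^{-2}.
\end{equation}
The choice~$K=j$ gives~\eqref{eq:Jj}.

For the other three bounds, truncate~\eqref{eq:mobius} at~$j\leq Y$. By~\eqref{eq:Jj}, the error is~$O(T^{2\delta}Y^{-\kappa})$. For~\eqref{eq:M}, apply~\eqref{eq:J} to each term, note that~$D^*(f^{(j)})\leq D(f)$, and optimize~$Y$. For~\eqref{eq:MK}, take~$Y=K$ and use~\eqref{eq:JK}.

For~\eqref{eq:M1}, compare~\eqref{eq:planch} with the same formula for~$w=\1$. In that case~$\delta=1$, $\nu$ is the Lebesgue measure, and~$m(c,d)=1$ for~$c<d$. We have~$(x/T)^{2\delta-1}=x/T+O(1-\delta)$ on~$[0,T]$. By Lemma~\ref{lem:nu}, the normalized $j$-th terms therefore differ by~$O(\Delta^\kappa/j)$. Optimizing~$Y$ finishes the proof.
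\end{proof}

\section{Proof of Theorems~\ref{th:distrib} and~\ref{th:asymp}}\label{sec:proof}

Let~$\cE=\cB-\cM$. By~\eqref{eq:sup}, the kernel~$(F-m)\1_{\X_T}$ of this bilinear form is bounded by~$L=CT^\ee$. We first treat progressions.

\begin{lemma}\label{lem:AP}
For all progressions~$P,P'\subset[T]$, we have~$\cE(\1_P,\1_{P'})\ll T^{2-\kappa}$.
\end{lemma}

\begin{proof}
Let~$\mathcal R=I\times I'\subset(0,T]^2$, where~$I,I'$ are intervals with integer endpoints, open on the left. Let~$r\in\cP_\ell$. We claim that the sums of~$F$ and of~$m$ over~$\{x\in\X\cap\mathcal R:\ x\equiv r\bmod\ell\}$ are both equal to
\begin{equation}\label{eq:rect}
\frac{\Lambda(\mathcal R)}{\zeta(2)|\cP_\ell|}+O(\ell^CT^{2-\kappa}).
\end{equation}

For~$F$, cut~$I'$ into~$O(H)$ intervals of length at most~$T/H$, where~$H=T^{\eta_2/4}$. On the interval with right endpoint~$Y$, replace~$\1_I(x_1)$ by~$\varphi(x_1/x_2)$, where~$\varphi$ is the indicator function of~$I/Y$ smoothed at scale~$1/H$. This affects only points within~$O(T/H)$ of the vertical sides of~$\mathcal R$. It thus changes the sum, and the corresponding $\Lambda$-integral, by~$O(LT^2/H)$. Proposition~\ref{prop:count} then gives the main term of~\eqref{eq:rect}, with a further error~$O(\ell^CH^2T^{2-\eta_2})$.

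For~$m$, use~\eqref{eq:mobius}, where~$f$ and~$g$ are the indicator functions of the two residue classes in~$I$ and~$I'$. The terms with~$\gcd(j,\ell)>1$ vanish because~$r\in\cP_\ell$. For the other terms, $D^*(f^{(j)}-(j\ell)^{-1}\1_I)\ll1/T$, and similarly for~$g$. By~\eqref{eq:J},
$$ J(f^{(j)},g^{(j)})=(j\ell)^{-2}\Lambda(\mathcal R)+O(T^{2-\kappa}). $$
Use this for~$j\leq T^{\kappa/2}$, and~\eqref{eq:Jj} for larger~$j$. The claim follows from the identity
$$ \sum_{\gcd(j,\ell)=1}\frac{\mu(j)}{(j\ell)^2}=\frac1{\zeta(2)|\cP_\ell|}. $$

Now let~$\kappa'>0$ be a small absolute constant. If one of the progressions has difference greater than~$T^{\kappa'}$, then~$\cE(\1_P,\1_{P'})\ll LT^{2-\kappa'}$. Otherwise, let~$\ell\leq T^{2\kappa'}$ be the product of the differences. Then~$\X\cap(P\times P')$ is a disjoint union of at most~$\ell^2$ sets of the above type, and~\eqref{eq:rect} applies.
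\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:asymp}]
By Theorem~\ref{th:inverse} and~\eqref{eq:M}, for all $1$-bounded~$f,g$,
\begin{equation}\label{eq:control}
\cE(f,g)\ll T^2\min\big(D(f),D(g)\big)^\kappa.
\end{equation}
Suppose~$|\cE(f,g)|=\lambda LT^2$, so that~$\lambda\leq1$. Let
$$ \psi(c)=\frac1{LT}\sum_{d:\,(c,d)\in\X_T}\big(F(c,d)-m(c,d)\big)g(d). $$
This function is $1$-bounded, and~$\cE(\overline\psi,g)=LT\sum|\psi|^2\geq\lambda^2T^2$ by the Cauchy--Schwarz inequality. By~\eqref{eq:control}, $D(\psi)\gg\lambda^C$. In other words, there is a progression~$P$ with~$|\cE(\1_P,g)|\gg\lambda^CLT^2$.

The same argument in the second variable gives~$P'$ with~$|\cE(\1_P,\1_{P'})|\gg\lambda^CLT^2$. Lemma~\ref{lem:AP} now shows that~$\lambda\ll T^{-\kappa}$. Hence~$\cE(f,g)\ll T^{2+\ee-\kappa}\leq T^{2\delta+2\ee-\kappa}$, and we take~$\Delta_0$ so small that~$\ee\leq\kappa/4$. The assertions on~$\delta$ and~$\nu$ are in Proposition~\ref{prop:merom}.
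\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:distrib}]
The even indices~$n\geq2$ with~$s(n+1)\leq T$ correspond to~$\X_T\smallsetminus\{(1,1)\}$. By Theorem~\ref{th:asymp} and~\eqref{eq:M1}, their total weight is
$$ T^{2\delta}\Big(\frac1{2\zeta(2)}+O(\Delta^\kappa+T^{-\kappa})\Big). $$
It is~$\gg T^{2\delta}$, also for bounded~$T$, since~$F(1,2)=w(1)\geq\frac12$. Dividing~\eqref{eq:asymp} by this weight and using~\eqref{eq:M1} gives~\eqref{eq:sets}.

For~\eqref{eq:inverse}, we may assume by homogeneity that~$\|f\|_\infty=\|g\|_\infty=1$. Then~$D(f),D(g)\geq1/T$, so the error term in~\eqref{eq:asymp} is absorbed by the bound~\eqref{eq:M}.
\end{proof}

\section{Prime numerators and ratio sets}\label{sec:appl}

We now prove Theorem~\ref{th:appl}.

\subsection{Prime numerators}

Let~$\vartheta(c)=\log c$ if~$c$ is prime, and~$\vartheta(c)=0$ otherwise. Let~$g(d)$ be the sign of the $d$-th difference in the statement. Theorem~\ref{th:asymp} gives
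$$ \cB(\vartheta,g)=\cM(\vartheta,g)+O(T^{2\delta-\eta}\log T). $$
By~\eqref{eq:sup}, the pairs~$(p,d)$ with~$p\mid d$ contribute~$O(T^{1+\ee}\log T)$ to~$J(\vartheta,g)$. So we may replace~$\cM$ by~$J$. The prime number theorem and~\eqref{eq:J} give
$$ J(\vartheta-\1,g)\ll T^{2\delta}\e^{-\kappa\sqrt{\log T}}. $$
Finally, $\sum_cm(c,d)=\nu((0,1])d^{2\delta-1}+O(1)$. This proves the first assertion. For the second, take~$w=\1_{[1,M-1]}$, for which~$\Delta\ll1/M$, and sum over dyadic ranges of~$d$.

\subsection{Ratio sets}

Here implied constants may depend on~$k$ and~$\alpha$. After removing its small elements, we may assume that~$A\subset[\alpha T/2,T]$ and~$|A|\geq\alpha T/2$. For a kernel~$W$ on~$[T]^2$, put
$$ \|W\|_\square=\frac1{T^2}\sup_{f,g}\Big|\sum_{c,d}W(c,d)f(c)g(d)\Big|,\qquad \mathcal N(W)=\frac1{T^k}\sum_{n\in A^k}\prod_{i<j}W(n_i,n_j), $$
where the supremum is over $1$-bounded functions. Suppose~$|W|,|W'|\leq Y$ on~$A^2$, with~$Y\geq1$. Replace~$W$ by~$W'$ in one factor at a time, and fix the variables which do not occur in that factor. This gives the usual counting inequality
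\begin{equation}\label{eq:counting}
|\mathcal N(W)-\mathcal N(W')|\leq k^2Y^{k^2}\|W-W'\|_\square.
\end{equation}

Let~$H$ be a large integer. Take~$w=\1_{[1,M-1]}$, with~$M\geq H$ so large that~$\ee$ and~$\Delta^\kappa$ are at most~$H^{-2}$. Define
$$ W(x)=T^{2-2\delta}\sum_{j\leq H}F(x/j),\qquad W_K(x)=T^{2-2\delta}\sum_{j\leq H}(m_K\1_\X)(x/j),\qquad W_0(x)=\1_{x_1\leq x_2}. $$
In each sum, only the term~$j=\gcd(x_1,x_2)$ can be nonzero. So~$W\leq T^\ee$, and by~\eqref{eq:sup} we have~$W_K\ll K^\ee$ on~$A^2$. Apply~\eqref{eq:asymp}, \eqref{eq:MK} and~\eqref{eq:M1} at the scales~$\lfloor T/j\rfloor$, and sum over~$j$. Since~$j^{2-2\delta}=1+O(1/H)$, and only~$O(T^2/H)$ pairs have a greatest common divisor exceeding~$H$, we obtain
$$ \|W-W_K\|_\square\ll K^{-\kappa}\quad(1\leq K\leq T),\qquad\|W-W_0\|_\square\ll H^{-1}+T^{-\kappa}. $$

Let~$T\geq H$ and~$K_i=H^{2^i}$, and let~$I$ satisfy~$K_I\leq T<K_{I+1}$. Apply~\eqref{eq:counting} to consecutive terms of the sequence
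$$ W_0,\ W_{K_0},\ W_{K_1},\ \dotsc,\ W_{K_I},\ W. $$
For~$H$ large in terms of~$k$, this gives
$$ \mathcal N(W)-\mathcal N(W_0)\ll\sum_{i\geq0}K_i^{2\ee k^2-\kappa}\ll H^{-\kappa/2}. $$
But~$\mathcal N(W_0)\geq(\alpha/2)^k/k!$. We may therefore fix~$H$ so that~$\mathcal N(W)\gg1$. Since~$W\leq T^\ee$, at least~$\gg T^{k-\ee k^2}$ tuples contribute to~$\mathcal N(W)$. For large~$T$ each of them is strictly increasing and has the required properties. We may assume~$\ee k^2<\alpha$, which completes the proof.\qed

\end{document}
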